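\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Nonuniformly elliptic concave equations]{Interior $C^2$ estimate for nonuniformly elliptic concave equations and its application}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an interior $C^2$ estimate for viscosity solutions of general concave, nonuniformly elliptic equations $F(D^2u)=f$. A solution that is uniformly close to a function with Hessian at most $\Lambda$ has Hessian at most $2\Lambda$, and the allowed distance is linear in the ellipticity at level $\Lambda$. This yields $C^{1,\alpha}$ and $W^{2,p}$ regularity criteria that depend only on the growth of the ellipticity ratio. As an application, we find the sharp exponents for all Hessian quotient equations $\frac{\sigma_k}{\sigma_l}(D^2u)=f$, with no convexity assumption. For $k-l\geq 3$ and $f\in C^{1,1}$, they are $\alpha>1-\frac{2}{k-l}$ and $p\geq\frac{(k-1)(k-l)}{2}$, in every dimension.
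\end{abstract}

\maketitle

\section{Introduction}

By the Evans-Krylov theorem, a $C^{1,1}$ solution of a concave elliptic equation is classical. When the equation is not uniformly elliptic, weaker solutions may be singular, as Pogorelov \cite{P} discovered for the Monge-Amp\`ere equation in dimension $n\geq 3$. Urbas \cite{U88} showed that this example is extremal: solutions in $C^{1,\alpha}$ with $\alpha>1-\frac2n$, or in $W^{2,p}$ with $p>\frac{n(n-1)}{2}$, are regular. Collins and Mooney \cite{CM} settled the endpoint $p=\frac{n(n-1)}{2}$.

It is natural to ask what takes the place of these exponents for other equations. Lu and Tsai \cite{LuT} answered this for convex solutions of $\frac{\sigma_n}{\sigma_k}(D^2u)=f$, by proving a Pogorelov type estimate. Very recently, Jin, Liu and Zhang \cite{JLZ} obtained the sharp H\"older exponent $1-\frac2k$ for the real and complex $k$-Hessian equations. These results concern particular operators. In this paper we show that regularity criteria of this kind hold for general concave equations
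\begin{equation}\label{eq}
F(D^2u)=f(x),
\end{equation}
and that the exponents can be read off from the ellipticity of $F$.

Throughout, $n\geq 2$, $\|M\|$ is the operator norm of a symmetric matrix $M$, and $DF=(F^{ij})$. We make the following standing assumptions.
\begin{itemize}
\item[(H1)] $\Gamma$ is a nonempty open convex set of symmetric $n\times n$ matrices with positive trace, and $M+N\in\Gamma$ for all $M\in\Gamma$ and $N\geq 0$.
\item[(H2)] $F\in C^1(\Gamma)\cap C^0(\overline\Gamma)$ is concave and unbounded. We have $F>0$ and $DF>0$ in $\Gamma$, and $F=0$ on $\partial\Gamma$.
\end{itemize}
We extend $F$ by zero outside $\Gamma$, so that it is continuous and nondecreasing on all symmetric matrices. No homogeneity, rotation invariance or divergence structure is assumed.

\begin{defi}
Let $f$ be positive and continuous. A continuous function $u$ is a viscosity subsolution (supersolution) of (\ref{eq}) if $F(D^2\varphi(x))\geq f(x)$ (respectively $\leq f(x)$) whenever $\varphi\in C^2$ touches $u$ locally from above (respectively below) at $x$. It is a viscosity solution if it is both.
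\end{defi}

We write $\mathcal C^\beta=C^{0,\beta}$ for $0<\beta\leq 1$ and $\mathcal C^\beta=C^{1,\beta-1}$ for $1<\beta\leq 2$, and denote the top order seminorm by $[f]_\beta$. The inequality $D^2v\leq\Lambda I$ means that $v-\frac\Lambda2|x|^2$ is concave.

\begin{theo}\label{T1}
For $0<\beta\leq 2$ there is $\epsilon>0$, depending only on $n$ and $\beta$, with the following property. Let $f\in\mathcal C^\beta(\overline B_\rho)$ with $f\geq f_0>0$, and let $u\in C^0(\overline B_\rho)$ be a viscosity solution of (\ref{eq}) in $B_\rho$. Let $\Lambda>0$, $0<\kappa_1\leq 1$ and $\kappa_2>0$ satisfy
\begin{equation}\label{ell}
DF(M)\geq\big(\kappa_1\tr DF(M)+\kappa_2\big)I\quad\text{if }F(M)\geq f_0,\ \|M\|\leq 2n\Lambda .
\end{equation}
Suppose there is $v\in C^0(\overline B_\rho)$ with $D^2v\leq\Lambda I$ such that $\omega=\osc_{\overline B_\rho}(u-v)$ satisfies
\begin{equation}\label{small}
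\omega\leq\epsilon\kappa_1\Lambda\rho^2,\qquad [f]_\beta\Big(\frac\omega\Lambda\Big)^{\beta/2}\leq\epsilon\kappa_2\Lambda .
\end{equation}
Then $u\in C^{1,1}(B_{\rho/2})$ and $-2(n-1)\Lambda I\leq D^2u\leq 2\Lambda I$ in $B_{\rho/2}$.
\end{theo}

Constants $\kappa_1,\kappa_2$ as in (\ref{ell}) exist for every $\Lambda$, by compactness, and a $C^{1,1}$ solution satisfies (\ref{small}) with $v=u$. Thus Theorem \ref{T1} characterizes the set where a solution is regular.

When the ellipticity degenerates at a polynomial rate, we obtain the following criteria.

\begin{theo}\label{T2}
Let $\Omega$ be a bounded domain, let $f\in\mathcal C^\beta(\overline\Omega)$ with $f\geq f_0>0$, and let $u$ be a viscosity solution of (\ref{eq}) in $\Omega$. Assume that for some $\gamma\geq 2$, $\mu\geq 1$ and $0<c_0\leq 1$,
\begin{equation}\label{pow}
DF(M)\geq c_0\left(\frac{\tr DF(M)}{(1+\|M\|)^{\gamma}}+\frac{1}{(1+\|M\|)^{\mu}}\right)I\quad\text{if }F(M)\geq f_0 .
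\end{equation}
Assume in addition either of the following:
\begin{enumerate}
\item $u\in C^{1,\alpha}(\overline\Omega)$, where $1-\frac2\gamma<\alpha<1$ and $\beta>(1-\alpha)(\mu-1)$;
\item $\gamma>2$, $f\in C^{1,1}(\overline\Omega)$ and $u\in W^{2,p}(\Omega)$ with $p\geq\frac{(n-d)\gamma}{2}$, where $1\leq d\leq n-1$ is such that
\begin{equation}\label{rank}
\begin{gathered}
DF(M)\text{ has at least $d$ eigenvalues }\geq c_0\big(1+\tr DF(M)\big)\\
\text{if }F(M)\geq f_0 .
\end{gathered}
\end{equation}
\end{enumerate}
Then $u\in C^2(\Omega)$, and $\|D^2u\|_{C^{0,\sigma}(\overline{\Omega'})}\leq C$ for every $\Omega'\Subset\Omega$. The constants $\sigma>0$ and $C$ depend only on $n$, $F$, $f_0$, the constants and exponents above, $\Omega'$, $\Omega$, and the norms of $f$ and $u$ in the stated spaces.
\end{theo}

Our application is to the Hessian quotient equation
\begin{equation}\label{quot}
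\frac{\sigma_k}{\sigma_l}(D^2u)=f(x),\qquad 1\leq l<k\leq n .
\end{equation}
We read it as $F(D^2u)=f^{1/(k-l)}$, where $F=(\sigma_k/\sigma_l)^{1/(k-l)}$ on G\aa rding's cone $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$.

\begin{theo}\label{T3}
Let $\Omega$ be a bounded domain, let $f>0$ on $\overline\Omega$, and let $u$ be a viscosity solution of (\ref{quot}) in $\Omega$. Assume either of the following:
\begin{enumerate}
\item $f\in C^{0,\beta}(\overline\Omega)$ with $0<\beta\leq 1$, and $u\in C^{1,\alpha}(\overline\Omega)$ with
\[
\max\Big\{1-\frac{2}{k-l},\,1-\beta\Big\}<\alpha<1;
\]
\item $k-l\geq 3$, $f\in C^{1,1}(\overline\Omega)$, and $u\in W^{2,p}(\Omega)$ with $p\geq\frac{(k-1)(k-l)}{2}$.
\end{enumerate}
Then the conclusion of Theorem \ref{T2} holds. If $f\in C^{1,1}$, then $u\in C^{3,\sigma}_{loc}(\Omega)$ for all $\sigma<1$. The same is true for the complex equation $\frac{\sigma_k}{\sigma_l}(u_{i\bar j})=f$ in $\mathbb C^n$, with $p\geq(k-1)(k-l)$ in (2).
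\end{theo}

\begin{rema}
\begin{enumerate}
\item The exponents for (\ref{quot}) are sharp. For $k-l\geq 3$, an example of the type found by Lu \cite{Lu} has analytic $f$, is not $C^{1,1}$, and lies in $C^{1,1-\frac{2}{k-l}}$ and in $W^{2,p}$ for all $p<\frac{(k-1)(k-l)}{2}$. For $0<\beta<1$ there is also a singular solution in $C^{1,1-\beta}$ with $f\in C^{0,\beta}$. Both examples are checked in Section 8.
\item For $k=n$, $n-l\geq 3$ and $f\in C^{1,1}$, Theorem \ref{T3} for the real equation is due to Lu and Tsai \cite{LuT}. An earlier Sobolev criterion in that case is in \cite{BCGJ}. For $k<n$ the solutions need not be convex, and the exponent $p$ does not depend on $n$.
\end{enumerate}
\end{rema}

\begin{rema}
\begin{enumerate}
\item If $F$ is semialgebraic, then (\ref{pow}) holds for some $\gamma$ and $\mu$, since a positive semialgebraic function of one variable decays at most polynomially. So every such equation has a H\"older threshold $\alpha_0<1$.
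\item The $k$-Hessian operator satisfies (\ref{pow}) with $\gamma=k$ and $\mu=1$. For it, the threshold $1-\frac2k$ was established in \cite{JLZ}, through a condition on local averages of $u$. Urbas \cite{U01} proved a Sobolev criterion with $p>\frac{k(n-1)}{2}$.
\end{enumerate}
\end{rema}

The closest general result is Savin's small perturbation theorem \cite{S}. It needs no concavity. However, it compares $u$ with a smooth solution, and its smallness constant comes from a Harnack inequality and the modulus of continuity of $DF$. In Theorem \ref{T1}, $v$ solves no equation, its Hessian is bounded from one side only, and the smallness is linear in $\kappa_1$. This linear dependence is what gives the sharp exponents.

Our proof of Theorem \ref{T1} never differentiates the equation. Let $U_m$ be the smallest function above $u$ with $D^2U_m\leq mI$. As in the work of Alvarez, Lasry and Lions \cite{ALL}, it is a subsolution up to a small error. Wherever $U_m>u$, the number $m$ is an eigenvalue of $D^2U_m$, so its Hessian differs from that of an envelope with a smaller parameter.

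The key step is to combine two such envelopes by a sup-convolution (compare \cite{ALL,LL}). The Hessian of the result exceeds the average of the two Hessians by a multiple of the square of their difference. This produces a strict subsolution, and ellipticity is used only at the lower of the two levels. Comparison with $u$ then improves the distance from $u$ to semiconcave functions superlinearly, and an iteration of De Giorgi type makes it zero.

For $W^{2,p}$ solutions we also prove a local maximum principle with respect to $d$-dimensional measures, by the Alexandrov-Bakelman-Pucci method. It is the reason that $n-d$, and not $n$, appears in the exponent.

\medskip

We close with the history of estimates that need no extra regularity of $u$. For $\sigma_2$, they are due to Heinz \cite{H} for $n=2$, Warren and Yuan \cite{WY} for $n=3$, Shankar and Yuan \cite{SY} for $n=4$, and Li and Wu \cite{LW1} for all $n$. Mooney \cite{M} had obtained an estimate in terms of the $W^{2,p}$ norm for any $p>2$, and H\"older data are treated in \cite{CZZ}. For $\sigma_k/\sigma_l=1$ with $k-l\leq 2$, see Qiu and Yan \cite{QY} and Li and Wu \cite{LW2}. These equations are the borderline case $\gamma=2$ of (\ref{pow}), and we do not recover the unconditional estimates for them. For $k-l\geq 3$ such estimates are false \cite{U90,Lu}.

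\medskip

The paper is arranged as follows. Section 2 contains basic facts on concave operators and Hessian quotients. Section 3 treats the envelopes and the local maximum principle. The key step is in Section 4, and Theorem \ref{T1} is proved in Section 5. In Section 6 we study second differences. Theorems \ref{T2} and \ref{T3} are proved in Sections 7 and 8.

\section{Preliminaries}

This section records the properties of the operators that we will need. We fix a smooth radial probability density $\zeta$ supported in $B_1$, and write $\zeta_s=s^{-n}\zeta(\cdot/s)$ and $u_s=u*\zeta_s$. If $f\in\mathcal C^\beta$ on a ball, and $\nu$ is a probability measure on that ball with barycenter $x$ and support in $\overline B_\ell(x)$, then
\begin{equation}\label{jensen}
\int f\,d\nu\geq f(x)-[f]_\beta\ell^\beta .
\end{equation}

\subsection{Concave operators}

For $M\in\Gamma$, let
\[
L_M(X)=F(M)+\tr\big(DF(M)(X-M)\big).
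\]
By concavity, $L_M\geq F$ on $\Gamma$. For every $X$, the function $t\mapsto F(X+tI)$ is continuous, nondecreasing and unbounded. Hence if $s>0$ and $F(X)\leq s$, there is $t\geq 0$ such that
\begin{equation}\label{raise}
M=X+tI\in\Gamma,\qquad F(M)=s,\qquad L_M(X)=s-t\tr DF(M).
\end{equation}
In particular, for $s>0$, we have $F(X)\geq s$ if and only if $L_M(X)\geq s$ for all $M\in\Gamma$.

\begin{lemm}\label{avg}
Let $f$ be positive and continuous.
\begin{enumerate}
\item Every viscosity subsolution of (\ref{eq}) is subharmonic.
\item If $u$ is a viscosity subsolution and $\nu$ is a compactly supported probability measure, then $u*\nu$ is a viscosity subsolution with right hand side $f*\nu$, wherever it is defined.
\item A semiconvex function satisfying $F(D^2u)\geq f$ almost everywhere is a viscosity subsolution.
\end{enumerate}
\end{lemm}

\begin{proof}
Part (1) follows from (H1). By the remark above, $u$ is a viscosity subsolution if and only if $L_M(D^2u)\geq f$ in the viscosity sense for all $M\in\Gamma$. These are linear inequalities with constant coefficients, for which the viscosity and distribution senses agree \cite{I}. This gives (2). It also gives (3), because the singular part of the Hessian of a semiconvex function is nonnegative.
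\end{proof}

\begin{lemm}\label{comp}
Let $u$ be a viscosity supersolution of (\ref{eq}). Let $W$ be semiconvex near $x_0$, with $F(D^2W-aI)\geq f+c$ almost everywhere for some constants $a,c>0$. Then for any $\bar x$, the function $W-u-\frac a4|x-\bar x|^2$ does not have a local maximum at $x_0$.
\end{lemm}

\begin{proof}
Suppose it does, and put $\varphi=W-\frac a4|x-\bar x|^2-\frac a4|x-x_0|^2$. Then $\varphi-u$ has a strict local maximum at $x_0$. For small $s$, the function $\varphi_s-u$ has a local maximum near $x_0$, where $F(D^2\varphi_s)\leq f$. But Lemma \ref{avg} gives $F(D^2\varphi_s)\geq f_s+c>f$ there, a contradiction.
\end{proof}

\subsection{Hessian quotient operators}

The operator $F=(\sigma_k/\sigma_l)^{1/(k-l)}$ satisfies (H1) and (H2) with $\Gamma=\Gamma_k$, see \cite{T}. Let $\lambda_1\geq\cdots\geq\lambda_n$ be the eigenvalues of $M\in\Gamma_k$, and let $\sigma_j(|i)$ denote $\sigma_j$ of the eigenvalues other than $\lambda_i$. We will use that $(\lambda|i)\in\Gamma_{k-1}$, and that for $1\leq j\leq k-1$,
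\begin{equation}\label{known}
\lambda_1\sigma_j(|i)\geq c\,\sigma_{j+1}\ \text{ for all }i,\qquad \sigma_j(|i)\geq c\,\sigma_j\ \text{ for }i\geq k,
\end{equation}
with $c=c(n,k)>0$. These inequalities are in \cite{CW} and \cite{LinT}.

\begin{lemm}\label{qell}
Let $1\leq l<k\leq n$ and $f_0>0$. Then $F=(\sigma_k/\sigma_l)^{1/(k-l)}$ satisfies (\ref{pow}) and (\ref{rank}) with
\[
\gamma=\max\{k-l,2\},\qquad \mu=2,\qquad d=n-k+1,
\]
and $c_0=c_0(n,k,f_0)$.
\end{lemm}

\begin{proof}
The eigenvalues of $DF(M)$ are
\[
F_i=\frac{F}{k-l}\left(\frac{\sigma_{k-1}(|i)}{\sigma_k}-\frac{\sigma_{l-1}(|i)}{\sigma_l}\right)
=\frac{F}{k-l}\cdot\frac{\sigma_{k-1}(|i)\sigma_l(|i)-\sigma_k(|i)\sigma_{l-1}(|i)}{\sigma_k\sigma_l}.
\]
The Newton-Maclaurin inequality in $n-1$ variables gives
\[
\sigma_k(|i)\sigma_{l-1}(|i)\leq\frac{l(n-k)}{k(n-l)}\,\sigma_{k-1}(|i)\sigma_l(|i).
\]
Put $q_j=\sigma_j/\sigma_{j-1}$ and $R=1+\|M\|$. The two expressions for $F_i$ show that
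\begin{equation}\label{Fi}
F_i\geq cF\,\frac{\sigma_{k-1}(|i)\,\sigma_l(|i)}{\sigma_k\,\sigma_l},\qquad \tr DF\leq\frac{CF}{q_k}.
\end{equation}
By (\ref{known}), $F_i\geq c\tr DF$ for $i\geq k$. Concavity and homogeneity give $\tr DF\geq F(I)$. This proves (\ref{rank}).

For all $i$, (\ref{known}) and (\ref{Fi}) give
\[
F_i\geq c\,\frac{Fq_{l+1}}{R^2},\qquad \frac{F_i}{\tr DF}\geq c\,\frac{q_{l+1}q_k}{R^2}.
\]
We have $F^{k-l}=q_{l+1}\cdots q_k$, and $q_j\leq Cq_{j'}\leq CR$ for $1\leq j'\leq j\leq k$ by the Newton-Maclaurin inequality. Hence $q_{l+1}\geq cF$. Also $q_{l+1}q_k\geq cF^{k-l}R^{2-(k-l)}$ if $k-l\geq 2$, while $q_{l+1}q_k=F^2$ if $k-l=1$. This proves (\ref{pow}).
\end{proof}

\section{Important Lemmas}

In this section we prepare the two main tools.

\subsection{Semiconcave envelope}

Let $u\in C^0(\overline B_\rho)$ and $m>0$. Define $U_m$ by requiring that $U_m-\frac m2|x|^2$ be the concave envelope of $u-\frac m2|x|^2$ on $\overline B_\rho$. By Carath\'eodory's theorem,
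\begin{equation}\label{env}
U_m(x)=\max\sum_j\theta_j\Big(u(x_j)-\frac m2|x_j-x|^2\Big),
\end{equation}
where the maximum is over convex combinations $x=\sum_j\theta_jx_j$ of at most $n+1$ points of $\overline B_\rho$. The function $U_m$ is continuous in $B_\rho$ and nonincreasing in $m$.

\begin{lemm}\label{envelope}
Let $f\in\mathcal C^\beta(\overline B_\rho)$ with $f\geq f_0>0$, and let $u\in C^0(\overline B_\rho)$ be a viscosity subsolution of (\ref{eq}). Suppose that $V\in C^0(\overline B_\rho)$ satisfies $D^2V\leq\Lambda_0I$ and $u\leq V\leq u+\omega$. Let $m>\Lambda_0>0$, and let $0<\ell<\rho$ satisfy $\ell^2\geq\frac{8\omega}{m-\Lambda_0}$. Then:
\begin{enumerate}
\item $u\leq U_m\leq V$, and $U_m\to u$ locally uniformly in $B_\rho$ as $m\to\infty$;
\item $U_m\in C^{1,1}(B_{\rho-\ell})$, and almost everywhere in $B_{\rho-\ell}$,
\[
-(n-1)mI\leq D^2U_m\leq mI,\qquad F(D^2U_m)\geq\max\big\{f_0,\ f-[f]_\beta\ell^\beta\big\};
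\]
\item if $U_m$ is twice differentiable at $x\in B_\rho$ and $U_m(x)>u(x)$, then $m$ is the largest eigenvalue of $D^2U_m(x)$.
\end{enumerate}
\end{lemm}

\begin{proof}
The inequalities in (1) follow from the definition. Let $x\in B_\rho$, and take a maximizing combination in (\ref{env}) with all $\theta_j>0$. Let $P\geq U_m$ be a quadratic polynomial with $D^2P=mI$ and $P(x)=U_m(x)$. Then $P(x_j)=u(x_j)$, and $P=U_m$ on the convex hull of the $x_j$. If $U_m(x)>u(x)$, this hull contains an open segment through $x$. This proves (3).

We have $P-V\geq-\omega$ on $\overline B_\rho$, and $P-V\leq 0$ at $x$ and at $x_j$. Since $D^2(P-V)\geq(m-\Lambda_0)I$, evaluating at the midpoint of $x$ and $x_j$ gives
\[
|x_j-x|^2\leq\frac{8\omega}{m-\Lambda_0}\leq\ell^2 .
\]
As $U_m(x)\leq\max_ju(x_j)$, the convergence in (1) follows.

Now let $x\in B_{\rho-\ell}$, so that $x_j\in B_\rho$. The function
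\[
y\mapsto\sum_j\theta_j\Big(u(y+x_j-x)-\frac m2|x_j-x|^2\Big)
\]
touches $U_m$ from below at $x$. By Lemma \ref{avg} and (\ref{jensen}), every $C^2$ function $\varphi$ touching $U_m$ from above at $x$ satisfies
\[
F(D^2\varphi(x))\geq\sum_j\theta_jf(x_j)\geq\max\big\{f_0,\ f(x)-[f]_\beta\ell^\beta\big\}.
\]
In particular $U_m$ is subharmonic in $B_{\rho-\ell}$. Together with $D^2U_m\leq mI$, this gives $D^2U_m\geq-(n-1)mI$ in the distribution sense. So $U_m$ is $C^{1,1}$, and (2) holds at every point of twice differentiability.
\end{proof}

\subsection{Local maximum principle}

Let $\mathcal M_d$ be the set of Borel measures $\nu\geq 0$ supported in $\overline B_2$ such that $\nu(B_s(x))\leq s^d$ for all $x$ and all $s>0$. Their total masses are at most $3^d$.

\begin{lemm}\label{abp}
Let $1\leq d\leq n$, $c_0>0$, $b\geq 0$ and $w\in C^0(\overline B_2)$. Suppose that whenever $\psi\in C^2$ touches $w$ from above at $x\in B_2$, there is a matrix $A\geq 0$ with $\tr A=1$ and at least $d$ eigenvalues $\geq c_0$, such that $\tr(AD^2\psi(x))\geq-b$. Then
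\[
\max_{\overline B_1}w\leq C\Big(b+\sup_{\nu\in\mathcal M_d}\int|w|\,d\nu\Big),
\]
where $C$ depends only on $n$ and $c_0$.
\end{lemm}

\begin{proof}
We may assume that $(2-|x|)^dw$ has a positive maximum, attained at $x_1\in B_2$. Put $s_1=\frac12(2-|x_1|)$ and $w_1=w(x_1)$. Then
\begin{equation}\label{pick}
\max_{\overline B_1}w\leq(2s_1)^dw_1,\qquad w\leq 2^dw_1\ \text{ in }\overline B_{s_1}(x_1).
\end{equation}
If $w_1\leq b$ we are done. Otherwise $\tilde w(y)=w(x_1+s_1y)/w_1$ satisfies the hypothesis in $B_1$ with $b=1$. Define
\[
g(y)=2^d|y|^2-\tilde w(y),\qquad g^*(\xi)=\max_{y\in\overline B_1}\big(\xi\cdot y-g(y)\big).
\]
We have $g(0)=-1$ and $g\geq 0$ on $\partial B_1$. So for $|\xi|<\frac14$, every maximizer $y$ lies in $B_1$ and satisfies $\tilde w(y)\geq\frac34$.

The convex function $g^*$ is twice differentiable at almost every $\xi\in B_{1/4}$. Fix such a point. The maximizer is $y_0=Dg^*(\xi)$. For $\eta>0$, put $H=D^2g^*(\xi)+\eta I$. Using $g(y)\geq\xi'\cdot y-g^*(\xi')$ with $\xi'=\xi+H^{-1}(y-y_0)$, we get for $y$ near $y_0$,
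\[
g(y)\geq g(y_0)+\xi\cdot(y-y_0)+\tfrac12H^{-1}(y-y_0)\cdot(y-y_0).
\]
Thus a function with Hessian $2^{d+1}I-H^{-1}$ touches $\tilde w$ from above at $y_0$, and $\tr(AH^{-1})\leq 2^{d+1}+1$ for some $A$ as in the hypothesis. Hence the quadratic form of $H^{-1}$ is bounded by $(2^{d+1}+1)/c_0$ on the unit sphere of a $d$-dimensional subspace. Letting $\eta\to 0$, we find that $D^2g^*(\xi)$ has at least $d$ eigenvalues $\geq c=c(n,c_0)>0$.

Let $\tilde\nu$ be the image of Lebesgue measure on $B_{1/4}$ under $Dg^*$. Given a ball $B_s(y)$, let $E$ be the set of points $\xi\in B_{1/4}$ of twice differentiability with $Dg^*(\xi)\in B_s(y)$. The gradient of the convex function $g^*+\frac s2|\xi|^2$ maps $E$ into $B_{2s}(y)$. Since the Monge-Amp\`ere measure dominates its absolutely continuous part,
\[
c^ds^{n-d}|E|\leq\int_E\det(D^2g^*+sI)\,d\xi\leq|B_{2s}| .
\]
Therefore $\tilde\nu(B_s(y))=|E|\leq C_1s^d$.

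The image of $C_1^{-1}s_1^d\,\tilde\nu$ under $y\mapsto x_1+s_1y$ is a measure $\nu\in\mathcal M_d$. It has mass $C_1^{-1}s_1^d|B_{1/4}|$ and is concentrated on $\{w\geq\frac34w_1\}$. So $s_1^dw_1\leq C\int|w|\,d\nu$, and (\ref{pick}) completes the proof.
\end{proof}

\section{Improvement of semiconcavity}

In this section we carry out the key step. At the cost of raising $\Lambda$ slightly and shrinking the ball, the distance from $u$ to semiconcave functions is multiplied by a factor that is small with the distance itself.

\begin{lemm}\label{key}
Let $f,u,\Lambda,\kappa_1,\kappa_2$ be as in Theorem \ref{T1}, without assuming (\ref{small}). Let $\Lambda\leq\Lambda_0<\Lambda_0+2\delta\leq 2\Lambda$, $0<r<\frac\rho2$ and $\omega>0$. Suppose that $V\in C^0(\overline B_\rho)$ satisfies $D^2V\leq\Lambda_0I$ and $u\leq V\leq u+\omega$. Put
\begin{equation}\label{param}
\ell=\Big(\frac{8\omega}{\delta}\Big)^{1/2},\qquad \tau=\frac{\delta^2}{32n\Lambda},\qquad t=\frac1\tau\left(\frac{8n\omega}{\kappa_1r^2}+\frac{2[f]_\beta\ell^\beta}{\kappa_2}\right).
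\end{equation}
If $t\leq\frac12$, then $0\leq U_{\Lambda_0+2\delta}-u\leq 7nt\omega$ in $\overline B_{\rho-2r}$.
\end{lemm}

\begin{proof}
Write $\Lambda_1=\Lambda_0+\delta$, $\Lambda_2=\Lambda_0+2\delta$ and $\overline U=U_{\Lambda_1}$. From $\delta\leq\frac\Lambda2$ and $t\leq\frac12$ we get
\[
4\sqrt{\omega/\Lambda}\leq\ell\leq r/3 .
\]
Lemma \ref{envelope} applies with this $\ell$ to all $U_m$ with $m\geq\Lambda_1$. In Steps 1 to 3, we fix $m\geq\Lambda_2$ and put $K=2nm^2/\Lambda\geq 2nm$.

\medskip

\emph{Step 1. The sup-convolution.} For $x\in B_{\rho-2\ell}$ and $|z|\leq\ell$, define
\begin{gather*}
\Psi(x,z)=(1-t)U_m(x+tz)+t\overline U\big(x-(1-t)z\big)-\frac K2t(1-t)|z|^2,\\
W(x)=\max_{|z|\leq\ell}\Psi(x,z).
\end{gather*}
Each $\Psi(\cdot,z)$ has Hessian at least $-(n-1)mI$, so $W$ is semiconvex.

In $B_{\rho-\ell}$ we have $0\leq\overline U-U_m\leq\omega$ and $D^2(\overline U-U_m)\leq nmI$. Taylor's formula with step $\sqrt{\omega/m}$ gives
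\[
G:=|D\overline U(x)-DU_m(x)|\leq n\sqrt{\omega m}.
\]
Since $D_z^2\Psi\leq-\frac K2t(1-t)I$, the maximizer $z=z(x)$ is unique and depends continuously on $x$. Moreover,
\[
\Psi(x,z)\leq\Psi(x,0)+t(1-t)\Big(G|z|-\frac K4|z|^2\Big).
\]
It follows that
\begin{gather}
|z(x)|\leq\frac{4G}{K}\leq\frac{2\Lambda\sqrt\omega}{m^{3/2}}\leq\frac\ell2,\label{zb}\\
0\leq W-\big((1-t)U_m+t\overline U\big)\leq\frac{tG^2}{K}\leq\frac n2\,t\omega\,\frac\Lambda m .\label{Wb}
\end{gather}

Put $y(x)=x+tz(x)$ and $\bar y(x)=x-(1-t)z(x)$, so that $x=(1-t)y+t\bar y$. By (\ref{zb}) the maximum is interior, and the critical equation reads
\[
Ky-DU_m(y)=K\bar y-D\overline U(\bar y).
\]
Both sides are bi-Lipschitz maps of their arguments on $B_{\rho-\ell}$, being gradients of uniformly convex $C^{1,1}$ functions. Hence $y(x)$ and $\bar y(x)$ are Lipschitz functions of each other, and $x$ is a Lipschitz function of either. In particular, preimages of null sets under $y$ and $\bar y$ are null. So for almost every $x$, the Hessians
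\[
D^2W(x),\qquad X=D^2U_m(y(x)),\qquad Y=D^2\overline U(\bar y(x))
\]
exist, and the inequalities of Lemma \ref{envelope}(2) hold for $X$ and $Y$.

\medskip

\emph{Step 2. A strict subsolution.} We claim that for almost every $x$ with $U_m(y(x))>u(y(x))$,
\begin{equation}\label{strict}
F\big(D^2W(x)-t\kappa_1\tau I\big)\geq f(x)+\frac{8n\kappa_2\omega}{\kappa_1r^2}.
\end{equation}

For any symmetric matrix $S$, the function $\xi\mapsto\Psi(x+\xi,z(x)+S\xi)$ touches $\xi\mapsto W(x+\xi)$ from below at $\xi=0$. Comparing Hessians,
\begin{align*}
D^2W(x)\geq{}&(1-t)X+tY\\
&+t(1-t)\Big[S(X-Y)+(X-Y)S+S\big(tX+(1-t)Y-KI\big)S\Big].
\end{align*}
We have $tX+(1-t)Y\geq-KI$. Taking $S=\frac{X-Y}{2K}$ gives
\begin{equation}\label{gain}
D^2W(x)\geq(1-t)X+tY+\frac{t}{4K}(X-Y)^2 .
\end{equation}

By Lemma \ref{envelope}(3), $X$ has the eigenvalue $m$, while $Y\leq\Lambda_1I$. So $X-Y$ has a unit eigenvector $e$ with eigenvalue at least $m-\Lambda_1$. Since
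\[
\frac{(m-\Lambda_1)^2}{4K}=\frac{\Lambda}{8n}\Big(1-\frac{\Lambda_1}{m}\Big)^2\geq\frac{\Lambda}{8n}\Big(\frac{\delta}{2\Lambda}\Big)^2=\tau,
\]
we obtain from (\ref{gain})
\[
D^2W(x)-t\kappa_1\tau I\geq(1-t)X+tY_1,\quad\text{where }Y_s=Y+s\tau(e\otimes e-\kappa_1I).
\]

For $0\leq s\leq 1$ we have $\|Y_s\|\leq 2(n-1)\Lambda+\tau\leq 2n\Lambda$. By (\ref{ell}), $\frac{d}{ds}F(Y_s)\geq\kappa_2\tau$ as long as $F(Y_s)\geq f_0$. Since $F(Y)\geq f_0$, this holds for all $s\in[0,1]$. Thus $Y_1\in\Gamma$ and $F(Y_1)\geq F(Y)+\kappa_2\tau$. Note that (\ref{ell}) is not applied to $X$, which may be much larger than $\Lambda$.

By concavity, Lemma \ref{envelope}(2) and (\ref{jensen}),
\begin{align*}
F\big(D^2W(x)-t\kappa_1\tau I\big)&\geq(1-t)F(X)+tF(Y)+t\kappa_2\tau\\
&\geq f(x)-2[f]_\beta\ell^\beta+t\kappa_2\tau .
\end{align*}
This is (\ref{strict}), by the definition of $t$.

\medskip

\emph{Step 3. Comparison with $u$.} Fix $\bar x\in\overline B_{\rho-2r}$. Put $Q=\frac14t\kappa_1\tau|x-\bar x|^2$ and
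\[
N_m=\max_{\overline B_r(\bar x)}\big((1-t)U_m+t\overline U-u-Q\big).
\]
Let $x_0$ be a maximum point of $W-u-Q$ in $\overline B_r(\bar x)$. This function is nonnegative at $\bar x$. It is negative on $\partial B_r(\bar x)$, because there $Q\geq 2n\omega$, while $W-u\leq(1+\frac n4)\omega$ by (\ref{Wb}). So $x_0$ is an interior point.

Let $y_0=y(x_0)$. If $U_m(y_0)>u(y_0)$, then by continuity (\ref{strict}) holds almost everywhere near $x_0$. This contradicts Lemma \ref{comp}. Therefore $U_m(y_0)=u(y_0)$.

Since $u\leq U_{2m}\leq U_m$, the nonnegative function $U_m-U_{2m}$ vanishes at $y_0$, and so does its gradient. Its Hessian is at most $2nmI$. By (\ref{zb}),
\[
U_m(x_0)-U_{2m}(x_0)\leq nm\,t^2|z(x_0)|^2\leq 2n\,t\omega\,\frac\Lambda m .
\]
Together with (\ref{Wb}), this gives
\begin{equation}\label{tele}
N_m\leq(W-u-Q)(x_0)\leq N_{2m}+3n\,t\omega\,\frac\Lambda m .
\end{equation}

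\medskip

\emph{Step 4. Summation.} The numbers $t$ and $\tau$, and hence $Q$, do not depend on $m$. By Lemma \ref{envelope}(1), $\limsup_{m\to\infty}N_m\leq t\omega$. Summing (\ref{tele}) over $m=2^i\Lambda_2$, $i\geq 0$, we get $N_{\Lambda_2}\leq(6n+1)t\omega$. Finally $\overline U\geq U_{\Lambda_2}$ and $Q(\bar x)=0$, so
\[
U_{\Lambda_2}(\bar x)-u(\bar x)\leq N_{\Lambda_2}\leq 7nt\omega .
\]
This proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We now iterate Lemma \ref{key}.

\begin{proof}[Proof of Theorem \ref{T1}]
Since $u$ is subharmonic, it is enough to show that $D^2u\leq 2\Lambda I$ in $B_{\rho/2}$. We may assume $\omega>0$. Put $\vartheta=16^{-2/\beta}$ and
\[
\Lambda^{(j)}=(2-2^{-j})\Lambda,\qquad \rho_j=\tfrac12(1+2^{-j})\rho,\qquad \omega_j=\vartheta^j\omega .
\]
We show by induction that there are $V_j\in C^0(\overline B_{\rho_j})$ with
\[
D^2V_j\leq\Lambda^{(j)}I,\qquad u\leq V_j\leq u+\omega_j .
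\]
For $j=0$, add a constant to $v$.

Given $V_j$, apply Lemma \ref{key} on $B_{\rho_j}$, with $\Lambda_0=\Lambda^{(j)}$, $\delta=2^{-j-2}\Lambda$, $r=2^{-j-3}\rho$ and $\omega_j$ in place of $\omega$. Then $\Lambda_0+2\delta=\Lambda^{(j+1)}$ and $\rho_j-2r=\rho_{j+1}$. By (\ref{param}) and (\ref{small}),
\[
t\leq C(n)\left((16\vartheta)^j\frac{\omega}{\kappa_1\Lambda\rho^2}+(8\vartheta^{\beta/2})^j\,\frac{[f]_\beta(\omega/\Lambda)^{\beta/2}}{\kappa_2\Lambda}\right)\leq 2C(n)\epsilon .
\]
Choose $\epsilon$ so that $14nC(n)\epsilon\leq\vartheta$. Then $t\leq\frac12$ and $7nt\omega_j\leq\omega_{j+1}$. So the envelope given by the lemma serves as $V_{j+1}$.

The functions $V_j-\Lambda|x|^2$ are concave, and they converge uniformly to $u-\Lambda|x|^2$ in $B_{\rho/2}$. Hence $D^2u\leq 2\Lambda I$ there.
\end{proof}

\section{Second differences of viscosity solutions}

In this section we restate Theorem \ref{T1} in terms of
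\[
\delta_h^2u(x)=u(x+h)+u(x-h)-2u(x),
\]
and we estimate this quantity for Sobolev solutions. Throughout, $u$ is a viscosity solution of (\ref{eq}) in $B_4$, $f\in\mathcal C^\beta(\overline B_4)$, $f\geq f_0>0$, and (\ref{pow}) holds.

\subsection{A criterion at one scale}

\begin{lemm}\label{second}
There are $\epsilon_1>0$ and $C$, depending only on $n,\beta,\gamma,\mu$ and $c_0$, such that the following holds. Let $0<r\leq\frac12$ and $H\geq 1$ satisfy
\[
r^2H^\gamma\leq\epsilon_1,\qquad [f]_\beta\,r^\beta H^{\mu-1}\leq\epsilon_1 .
\]
If $\delta_h^2u\leq Hr^2$ in $\overline B_1$ for all $|h|\leq r$, then $u\in C^{1,1}(B_{1/2})$ and $\|D^2u\|\leq CH$ in $B_{1/2}$.
\end{lemm}

\begin{proof}
Let $x\in\overline B_1$. Since $u$ is subharmonic, $\int_{B_r}\delta_h^2u(x)\,dh\geq 0$. Hence $\int_{B_r}|\delta_h^2u(x)|\,dh\leq 2Hr^2|B_r|$. We also have
\[
u_r(x)-u(x)=\frac12\int\zeta_r(h)\,\delta_h^2u(x)\,dh,\qquad D^2u_r(x)=\frac12\int D^2\zeta_r(h)\,\delta_h^2u(x)\,dh .
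\]
So $0\leq u_r-u\leq Hr^2$ and $D^2u_r\leq\Lambda I$ in $\overline B_1$, where $\Lambda=C_nH$ and $C_n\geq 1$. By (\ref{pow}), condition (\ref{ell}) holds with $\kappa_1=cH^{-\gamma}$ and $\kappa_2=cH^{-\mu}$. With $v=u_r$ and $\rho=1$, we have $\omega/\Lambda\leq r^2$. Thus (\ref{small}) holds if $\epsilon_1$ is small, and Theorem \ref{T1} applies.
\end{proof}

\begin{rema}
Take $H=\epsilon_1^{1/\gamma}r^{-2/\gamma}$ and let $r\to 0$. If $\beta>\frac{2(\mu-1)}{\gamma}$, we see that the critical exponent $\alpha=1-\frac2\gamma$ is also enough for regularity, provided the H\"older seminorm of $Du$ is small.
\end{rema}

\subsection{$W^{2,p}$ solutions}

\begin{lemm}\label{sob}
Assume (\ref{rank}) with $d\leq n-1$, and put $q=n-d$. Let $f\in C^{1,1}(\overline B_4)$ and $u\in W^{2,q}(B_4)$. Then for $L\geq 1$ and $|h|\leq r\leq\frac12$,
\[
\max_{\overline B_1}\delta_h^2u\leq C\Big(Lr^2+r\,\big\|(|D^2u|-L)^+\big\|_{L^q(B_4)}\Big),
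\]
where $C$ depends only on $n$, $c_0$ and $[f]_2$.
\end{lemm}

\begin{proof}
For small $s>0$, let $\varphi=\frac12\big(u_s(\cdot+h)+u_s(\cdot-h)\big)$. By Lemma \ref{avg} and (\ref{jensen}), in $\overline B_2$ we have $D^2\varphi\in\Gamma$ and $F(D^2\varphi)\geq f-[f]_2(r+s)^2$.

Suppose $\psi$ touches $w=\varphi-u$ from above at $x\in B_2$. Then $\varphi-\psi$ touches $u$ from below, so $X=D^2\varphi(x)-D^2\psi(x)$ satisfies $F(X)\leq f(x)$. By (\ref{raise}), there is $M\in\Gamma$ with $F(M)=f(x)$ and $L_M(X)\leq f(x)$. Therefore
\[
f(x)-[f]_2(r+s)^2\leq L_M(D^2\varphi(x))\leq f(x)+\tr\big(DF(M)D^2\psi(x)\big).
\]
By (\ref{rank}), Lemma \ref{abp} applies to $w$, with $A=DF(M)/\tr DF(M)$ and $b=c_0^{-1}[f]_2(r+s)^2$. Letting $s\to 0$ and using H\"older's inequality,
\begin{equation}\label{loc}
\max_{\overline B_1}\delta_h^2u\leq C\Big(r^2+\sup_{\nu\in\mathcal M_d}\|\delta_h^2u\|_{L^q(\nu)}\Big).
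\end{equation}

To estimate the last term, put $g=(|D^2u|-L)^+$ and
\[
T_s(x)=s^{-n}\int_{B_{2s}(x)}|D^2u|,\qquad 0<s\leq r .
\]
The kernel $\zeta_{s/2}-\zeta_s$ annihilates affine functions, so Poincar\'e's inequality gives $|u_{s/2}-u_s|\leq Cs^2T_s$. Also $|\delta_h^2u_r|\leq Cr^2T_r$. Since $u$ is continuous, $u-u_r$ is the pointwise sum of the functions $u_{s/2}-u_s$ over $s=2^{-i}r$, $i\geq 0$. Thus for $x\in\overline B_2$,
\begin{equation}\label{dyadic}
|\delta_h^2u(x)|\leq C\sum_{s=2^{-i}r}s^2\big(T_s(x-h)+T_s(x)+T_s(x+h)\big).
\end{equation}

Let $\nu$ be a measure in $\mathcal M_d$, or its translate by $\pm h$. By Jensen's inequality and Fubini's theorem,
\[
\int\Big(s^{-n}\int_{B_{2s}(x)}g\Big)^qd\nu(x)\leq Cs^{-n}\int_{B_4}g(y)^q\,\nu(B_{2s}(y))\,dy\leq Cs^{d-n}\int_{B_4}g^q .
\]
Since $|D^2u|\leq L+g$ and $n-d=q$, we get
\[
\|T_s\|_{L^q(\nu)}\leq C\big(L+s^{-1}\|g\|_{L^q(B_4)}\big).
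\]
Inserting this in (\ref{dyadic}) and (\ref{loc}) proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{T2}}

We first bound the Hessian in each of the two cases, and then apply the uniformly elliptic theory.

\begin{proof}[Proof of Theorem \ref{T2}]
The rescaling $R^{-2}u(x_0+Rx)$ does not change $F$. So by covering $\Omega'$ we may assume $\Omega=B_4$ and prove the estimate in $B_{1/4}$.

\medskip

\emph{Case (1).} We have $\delta_h^2u\leq Hr^2$ for $|h|\leq r$, with $H=(1+2[Du]_{C^{0,\alpha}})r^{\alpha-1}$. Then
\[
r^2H^\gamma\leq Cr^{2-\gamma(1-\alpha)},\qquad r^\beta H^{\mu-1}\leq Cr^{\beta-(1-\alpha)(\mu-1)} .
\]
Both exponents are positive. For a small $r$ depending only on the data, Lemma \ref{second} gives $\|D^2u\|\leq C$ in $B_{1/2}$.

\medskip

\emph{Case (2).} Put $q=n-d$. We may assume $p=\frac{q\gamma}{2}$, and then $p>q$. By (\ref{rank}) we have $\tr DF\geq c_0$. So after decreasing $c_0$, we may take $\mu=\gamma$ in (\ref{pow}), and $\beta=2$.

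Let $0<\eta\leq\frac12$ be fixed below, and let
\[
J(L)=L^{p-q}\int_{B_4}\big((|D^2u|-L)^+\big)^q .
\]
By Fubini's theorem,
\[
\int_1^\infty J(L)\,\frac{dL}{L}\leq\frac{1}{p-q}\int_{B_4}|D^2u|^p .
\]
Hence $J(L)\leq\eta^q$ for some $L\in[1,L_1]$, where $L_1$ depends only on $\eta,p,q$ and $\|D^2u\|_{L^p}$. Put $r=\eta L^{-\gamma/2}$. The inequality $J(L)\leq\eta^q$ says that
\[
\big\|(|D^2u|-L)^+\big\|_{L^q(B_4)}\leq rL .
\]
By Lemma \ref{sob}, $\delta_h^2u\leq Hr^2$ in $\overline B_1$ for all $|h|\leq r$, where $H=C_2L$ and $C_2\geq 1$ does not depend on $\eta$. Now
\[
r^2H^\gamma=C_2^\gamma\eta^2,\qquad [f]_2\,r^2H^{\gamma-1}\leq[f]_2\,C_2^\gamma\eta^2 .
\]
Fix $\eta$ so that both are at most $\epsilon_1$. Lemma \ref{second} gives $\|D^2u\|\leq CL_1$ in $B_{1/2}$.

\medskip

\emph{Conclusion.} In both cases $\|D^2u\|\leq C$ and $F(D^2u)=f$ almost everywhere in $B_{1/2}$. So $D^2u$ takes values in the compact subset $\mathcal K=\{M:\|M\|\leq C,\ F(M)\geq f_0\}$ of $\Gamma$. The operator $\overline F=\min_{M\in\mathcal K}L_M$ is concave and uniformly elliptic, and it equals $F$ on $\mathcal K$. Thus $u$ is a $C^{1,1}$ strong solution of $\overline F(D^2u)=f$, and hence a viscosity solution \cite{L}. The theorems of Evans-Krylov and Caffarelli \cite[Theorems 6.6 and 8.1]{CC} give the $C^{2,\sigma}$ estimate in $B_{1/4}$.
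\end{proof}

\section{Proof of Theorem \ref{T3}}

In this section we return to Hessian quotient equations, and we show that the exponents cannot be lowered.

\subsection{Regularity}

\begin{proof}[Proof of Theorem \ref{T3}]
The function $f^{1/(k-l)}$ is as regular as $f$. By Lemma \ref{qell}, Theorem \ref{T2} applies with $\gamma=\max\{k-l,2\}$, $\mu=2$ and $n-d=k-1$. Its hypotheses (1) and (2) become those of Theorem \ref{T3}. If $f\in C^{1,1}$, Schauder theory improves $C^{2,\sigma}$ to $C^{3,\sigma}$ for every $\sigma<1$.

For the complex equation, let $\pi$ be the linear map taking the real Hessian on $\mathbb R^{2n}$ to the complex Hessian. Then $F\circ\pi$ satisfies (H1) and (H2) on $\pi^{-1}(\Gamma_k)$, and $\|\pi M\|\leq\|M\|$. The eigenvalues of $D(F\circ\pi)$ are the numbers $\frac14F_i$, each repeated twice. So $\gamma$ and $\mu$ are unchanged, and $2n-d=2(k-1)$. We apply Theorem \ref{T2} in dimension $2n$.
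\end{proof}

\subsection{The exponents $1-\frac{2}{k-l}$ and $\frac{(k-1)(k-l)}{2}$}

We follow Pogorelov \cite{P} and Lu \cite{Lu}. Let $k-l\geq 3$, and put
\[
u=g\,r^a,\qquad g=1+x_k^2,\qquad r^2=x_1^2+\cdots+x_{k-1}^2,\qquad a=2-\frac{2}{k-l}.
\]
For $r>0$, the eigenvalues of $r^{2-a}D^2u$ are $ag$ with multiplicity $k-2$, zero with multiplicity $n-k$, and those of the block
\[
\begin{pmatrix}a(a-1)g&2ax_kr\\ 2ax_kr&2r^2\end{pmatrix}.
\]
The determinant of the block is $r^2\Theta$, where $\Theta=2a(a-1)g-4a^2x_k^2$ is positive near the origin. There $u$ is convex, and
\[
\sigma_k(D^2u)=r^{k(a-2)+2}(ag)^{k-2}\Theta,\qquad \sigma_l(D^2u)=r^{l(a-2)}P(x_k,r^2),
\]
with $P$ a polynomial and $P(0,0)>0$. Since $(k-l)(a-2)+2=0$, the quotient extends to a positive analytic function $f$ near the origin.

At points of $\{r=0\}$, no $C^2$ function touches $u$ from above. A function touching from below has nonpositive Hessian on a subspace of dimension $n-k+1$. This Hessian is not in $\Gamma_k$, because matrices in $\Gamma_k$ have at least $k$ positive eigenvalues. So $u$ is a viscosity solution near the origin. It lies in $C^{1,1-\frac{2}{k-l}}$, and $|D^2u|$ is comparable to $r^{-2/(k-l)}$. Hence $u\notin C^{1,1}$, and $u\in W^{2,p}$ exactly when $p<\frac{(k-1)(k-l)}{2}$.

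\subsection{The exponent $1-\beta$}

Let $0<\beta<1$, and put
\[
u=\frac{|x_1|^{2-\beta}}{(2-\beta)(1-\beta)}+\frac12\sum_{i\geq 2}x_i^2,\qquad
f=\frac{\binom{n-1}{k-1}+\binom{n-1}{k}|x_1|^\beta}{\binom{n-1}{l-1}+\binom{n-1}{l}|x_1|^\beta}.
\]
Then $u\in C^{1,1-\beta}\setminus C^{1,1}$ near the origin, $f$ is positive and of class $C^{0,\beta}$, and (\ref{quot}) holds for $x_1\neq 0$.

At points of $\{x_1=0\}$, no $C^2$ function touches $u$ from above. If $\varphi$ touches from below and $\eta>0$, then $D^2\varphi\leq(1+\eta)\diag(m,1,\dots,1)$ for large $m$. As $m\to\infty$, the value $F(\diag(m,1,\dots,1))$ increases to $f(0)^{1/(k-l)}$. Letting $\eta\to 0$ gives $F(D^2\varphi)\leq f(0)^{1/(k-l)}$. So $u$ is a viscosity solution, and the condition $\alpha>1-\beta$ is sharp as well.

\end{document}
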